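\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\NN{\mathcal N}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\vk{\varkappa}
\newcommand\uN{\underline N}
\newcommand\lx{\lessapprox}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}

\begin{document}
\title[Blow-up for the defocusing quintic NLS]{Finite time blow-up for the defocusing quintic NLS\\ on $3d$ compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact $3d$ manifold carries a smooth Riemannian metric for which the defocusing quintic Schr\"odinger equation has smooth solutions, of arbitrarily small energy, whose $H^s$ norms become infinite in finite time for every $s>1$. Thus global regularity for the energy-critical NLS, known on the torus and on the sphere, fails on general compact manifolds.
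\end{abstract}
\maketitle

\section{Introduction}

Let $(M^3,g)$ be a compact Riemannian manifold without boundary, and consider the defocusing Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta_gu=|u|^{p-1}u,\quad (t,x)\in\R\times M^3,\\
u(0,x)=\varphi(x).
\end{cases}
\end{equation}
The mass and the energy,
$$\int_{M^3}|u|^2\,\mathrm{dvol}_g,\qquad \int_{M^3}\Big(\frac12|\nabla_gu|_g^2+\frac1{p+1}|u|^{p+1}\Big)\mathrm{dvol}_g,$$
are conserved and control the $H^1$ norm. The growth of higher Sobolev norms measures how fast the equation can send energy to high frequencies.

For $p\le3$ this speed is limited on every manifold. Burq, G\'erard and Tzvetkov \cite{BGT} proved global regularity for $p=3$. Planchon, Tzvetkov and Visciglia \cite{PTV} showed that Sobolev norms then grow at most exponentially, and that the $H^2$ norm grows at most polynomially if $2<p<3$. In nonpositive curvature, Huang and Quinn \cite{HQ} improved the cubic bound to $\exp(C\sqrt T)$. For solutions with growing norms on $\mathbb T^2$, see \cite{CKSTT2,Ch}.

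It is natural to ask whether a theory valid for all metrics extends up to the energy-critical power $p=5$, as it does on $\R^3$ \cite{CKSTT}. For $p=5$, global regularity is known on $\mathbb T^3$ \cite{HTT,IP}, on $\mathbb S^3$ \cite{PTW} and on small perturbations of $\R^3$ \cite{J}. For small energy it is also known on Zoll manifolds \cite{H} and on $\mathbb S^1\times\mathbb S^2$ \cite{HS}. The case of an arbitrary compact $3d$ manifold, described in \cite{HS} as the central question, has remained open even for small energy. The blow-up results for defocusing NLS that we know of in the literature \cite{MRRS,BCGS} concern energy-supercritical powers.

We answer the question in the negative. From now on $p=5$.

\begin{theorem}\label{main}
Every compact manifold $M^3$ without boundary carries a $C^\infty$ metric $g$ with the following property. For every $\varepsilon>0$ there is $\varphi\in C^\infty(M^3)$ with $\|\varphi\|_{H^1}\le\varepsilon$ such that the smooth solution of
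$$i\partial_tu+\Delta_gu=|u|^4u,\qquad u(0)=\varphi,$$
has a finite lifespan $T\le\varepsilon$. Moreover, as $t\to T$,
\begin{equation}\label{rate}
\|u(t)\|_{H^s(M^3)}\ge (T-t)^{-(s-1)+o(1)}\qquad\text{for every }s>1,
\end{equation}
with equality for $1<s<4/3$.
\end{theorem}

We describe the mechanism. A wave of frequency $N$ and small $H^1$ norm $a$ which focuses at a point feels the nonlinearity for a time $N^{-2}$. This changes the distribution of its energy among frequencies by $O(a^6)$. If the wave is suitably reshaped between focusings, about $a^{-4}$ of them multiply its frequency by $e$, with almost no loss of energy (Section \ref{s:cascade}). We build a metric whose \emph{linear} flow reshapes and refocuses the wave in time $N^{-1+o(1)}$ (Sections \ref{s:metric} and \ref{s:refocus}). These times are summable along the cascade.

The metric contains a hyperbolic closed geodesic whose stable and unstable manifolds coincide on open sets. A beam which follows this geodesic for a length close to $\log N$ comes out Fourier transformed. Perturbations of the metric of size $N^{-1+o(1)}$ then act as lenses, filters and switches. To undo dispersion, we use them to read the binary digits of the frequency and to delay the wave accordingly.

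These devices are imperfect, and each stage of the cascade amplifies the earlier errors. We therefore let the metric depend on the radiation which the error produces at each focusing, and we close the construction with a fixed point theorem (Sections \ref{s:lin} and \ref{s:proof}).

Several ingredients have precedents. Designing a blow-up as a machine that passes energy to the next scale is an idea of Tao \cite{T}, who designs the nonlinearity instead of the metric. Turaev \cite{Tu} used small perturbations along a homoclinic band to generate arbitrary classical dynamics. Paul \cite{P} studied the reconstruction of wave packets along a homoclinic loop at logarithmic times. Lenses and filters are standard in Fourier optics \cite{G}. The operator $n$ of Section \ref{s:cascade} is the quintic version of the continuous resonant nonlinearity of \cite{FGH}. Apart from standard tools, the only result we use is the Strichartz estimate of \cite{BGT}.

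\begin{rem}\label{rem:H1}
The singularity is a loss of smoothness, not a concentration of energy. The norm $\|u(t)\|_{L^\infty}$ is unbounded, but $u(t)$ converges in $H^1$ as $t\to T$.
\end{rem}

\begin{rem}
The metric can be prescribed outside a topological ball. It is specially constructed and not analytic. We make no claim about generic metrics, about $3<p<5$, or about the optimality of the cubic bound of \cite{PTV}.
\end{rem}

\section{Linear Strichartz Estimates}

\subsection{Notation}
We write $\NN(u)=|u|^4u$ and $\|\cdot\|_{S(I)}=\|\cdot\|_{L^4(I;L^\infty)}$. The Euclidean Laplacian is $\Delta$. To a large integer $j$ we attach
$$N=e^j,\qquad a=e^{-\sqrt j},\qquad q_m=\exp\big(j^{1-2^{-m}}\big)\quad(1\le m\le5),$$
and we write $N_j,a_j$ when needed. Thus $q_1=a^{-1}$ and $q_5=N^{o(1)}$, while $j^C\ll q_1$ and $q_m^C\ll q_{m+1}$ for every $C$. The notation $A\lx B$ means $A\le Cj^CB$. The positive constants $c,C$ may change from line to line.

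For a function $f$ on $\R^3$ we put $f^h(x)=e^{h/2}f(e^hx)$. We call $w=f^j$ \emph{$j$-regular} if $\hat f$ is supported in $j^{-4}\le|\xi|\le j^4$ and $\|\hat f\|_{C^m}\le q_1^{C_m}$ for every $m$.

All our metrics are Euclidean on a coordinate ball $\{|x|<2\}$. Fix a radial $\chi\in C_c^\infty(|x|<3/2)$ equal to $1$ for $|x|\le1$. Given points $x_k$ with $|x_k|\le N^{-1/2}$, set $\iota_kw=\chi\,w(\cdot-x_k)$. For $j$-regular $w$, non-stationary phase and the dispersive estimate give
\begin{equation}\label{eucl}
\begin{gathered}
e^{it\Delta_g}\iota_kw=\iota_ke^{it\Delta}w+O(N^{-\infty})\quad\text{for }|t|\le 2N^{-3/2},\\
\|e^{it\Delta}w\|_{L^\infty}\le N^{1/2+o(1)}\langle N^2t\rangle^{-3/2}.
\end{gathered}
\end{equation}

\subsection{Strichartz estimates on $M^3$}
Let $\|f\|_{H^s}=\|(1-\Delta_g)^{s/2}f\|_{L^2}$. For $\La\ge1$ define
$$|f|_\La=\big\|\min\big(\La,\La^{-1}(1-\Delta_g)\big)f\big\|_{L^2}\simeq\inf_{f=f_0+f_1}\La\|f_0\|_{L^2}+\La^{-1}\|f_1\|_{H^2}.$$
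These norms are preserved by $e^{it\Delta_g}$, and $|f|_\La\le\La^{1-s}\|f\|_{H^s}$ for $0\le s\le2$. Up to a constant, the infimum is attained by $f_1=e^{(\Delta_g-1)/\La^2}f$, for which $\|f_1\|_{L^\infty}\le\|f\|_{L^\infty}$. Writing $fh=f_1h_1+f_0h+f_1h_0$ and using the tame product estimate in $H^2$, we get
\begin{equation}\label{tame}
|fh|_\La\lesssim\|f\|_{L^\infty}|h|_\La+\|h\|_{L^\infty}|f|_\La .
\end{equation}

By \cite{BGT}, if $f$ has spectral frequencies $\lesssim\La$ and $|I|\le\La^{-1}$, then $\|e^{it\Delta_g}f\|_{L^4(I;L^3)}\lesssim\|f\|_{L^2}$. Bernstein's inequality and Duhamel's formula give the following statement.

\begin{proposition}
Let $(i\partial_t+\Delta_g)w=G$ on an interval $I\ni t_0$, where $G$ may contain Dirac masses in time. Then
\begin{equation}\label{str}
\|w\|_{S(I)}\lesssim\sum_{\La\ \mathrm{dyadic}}\min\big\{|I|^{1/4}\La^{1/2},(1+\La|I|)^{1/4}\big\}\Big(|w(t_0)|_\La+\int_I|G|_\La\Big).
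\end{equation}
In particular, with $\|f\|_{(N)}=N\|f\|_{L^2}+N^{-1}\|f\|_{H^2}$,
\begin{equation}\label{str2}
\|w\|_{S(I)}\lesssim(1+N|I|)^{1/4}\Big(\|w(t_0)\|_{(N)}+\int_I\|G\|_{(N)}\Big).
\end{equation}
\end{proposition}

The constants are uniform over our metrics, which will be small $C^\infty$ perturbations of a fixed one. We also use the elementary local theory: a smooth solution of \eqref{nls} continues as long as its $S$ norm is finite, and on compact time intervals it depends continuously on the datum and on the metric.

\section{A Cascade for the Euclidean Scattering Map}\label{s:cascade}

For $w$ on $\R^3$ define its energy density in the variable $s=\log|\xi|$ by
$$e_w(s)=(2\pi)^{-3}e^{5s}\int_{\mathbb S^2}|\hat w(e^s\theta)|^2d\theta .$$
The first nonlinear term of the scattering map is
$$n(f)=-i\int_\R e^{-it\Delta}\NN(e^{it\Delta}f)\,dt .$$
We have $e_{f^h}=e_f(\cdot-h)$ and $n(f^h)=n(f)^h$. Moreover
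\begin{equation}\label{res}
\widehat{n(f)}(\xi)=-i\int\hat f(\xi+\eta_1)\overline{\hat f(\xi+\eta_2)}\hat f(\xi+\eta_3)\overline{\hat f(\xi+\eta_4)}\hat f(\xi+\eta_5)\,dm(\eta),
\end{equation}
where $dm=c\,\delta(\sum(-1)^l\eta_l)\,\delta(\sum(-1)^l|\eta_l|^2)\,d\eta$ is a positive, locally finite measure. Hence, if $\hat f$ is smooth and supported in $\bar B(e_3,r)$, then $\widehat{n(f)}$ is smooth and supported in $\bar B(e_3,5r)$. Here $e_3=(0,0,1)$.

In the next proposition $w_k$ is the wave arriving at the $k$-th focus. Its part $p_k$ interacts, while $\rho_k$ is a passive reservoir. Condition (iii) says that the outgoing wave has enough energy at each frequency to be reshaped into $w_{k+1}$.

\begin{proposition}\label{cascade}
There are a constant $C_0$ and a set $\mathcal F$ of functions, whose Fourier transforms form a bounded subset of $C_c^\infty(B(e_3,1/50))$, with the following property. For every integer $K\ge1$ and every large $j_0$ there is a sequence $w_k=p_k+\rho_k$, $k\ge1$, whose indices are divided into consecutive finite nonempty stages $\mathcal S_j$, $j\ge j_0$, such that for $k\in\mathcal S_j$:
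\begin{itemize}
\item[(i)] $p_k=\alpha_kf_k^{h_k}$ with $f_k\in\mathcal F$, $a\lx\alpha_k\lesssim a$ and $|h_k-j|\le3\log j$. Each stage is a union of groups of $K$ consecutive indices on which $\alpha_k,h_k$ are constant, and
\begin{equation}\label{phase}
\sum_{k\in\mathcal S_j,\ h\le h_k\le h+1}\alpha_k^4\le C_0\qquad\text{for every }h.
\end{equation}
\item[(ii)] $p_k,\rho_k,n(p_k),w_{k+1}$ are $j$-regular, with Fourier support in $\{\xi_3\ge|\xi|/2\}$. Also $e_{w_k}\lx a^2$ and $\|e^{it\Delta}\rho_k\|_{S(\R)}\le a^5$.
\item[(iii)] $\sqrt{e_{w_{k+1}}}\le\big(\sqrt{e_{w_k+n(p_k)}}-\zeta\big)_+$, where $\zeta=a^{41/8}$.
\end{itemize}
\end{proposition}

Note that (i) implies $\#\mathcal S_j\lx a^{-4}$. The proof uses two profiles. The first moves energy where energy is already present.

\begin{lemma}\label{pump}
Let $\beta\ge1$ and $\kappa(x)=(e^{-x}+e^{\beta x})^{-1}$. There is $f$ with $\hat f\in C_c^\infty(B(e_3,1/100))$ such that $\sigma=e_{f+n(f)}-e_f-e_{n(f)}$ satisfies $\sigma*\kappa=-E'$, where $c\kappa\le E\le C\kappa$.
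\end{lemma}

\begin{proof}
For $\hat\phi\in C_c^\infty$ let $H(\phi)=\frac13\|e^{it\Delta}\phi\|_{L^6_{t,x}}^6$ and $\varpi_\phi=2(2\pi)^{-3}\Re\big(\bar{\hat\phi}\,\widehat{n(\phi)}\big)$. For a real polynomial $m$,
$$\int m\,\varpi_\phi\,d\xi=\frac d{d\tau}H(e^{i\tau m(D)}\phi)\Big|_{\tau=0}.$$
This vanishes for $m=1,\xi_l,|\xi|^2$. By dispersion, $H(e^{i\tau D_3^2}\phi)\lesssim\int\langle t\rangle^{-4}\langle t-\tau\rangle^{-2}dt\to0$ as $\tau\to-\infty$. We may therefore fix $\phi$ with $\int\xi_3^2\varpi_\phi>0$.

For small $r$ let $\hat f$ be the multiple of $\hat\phi((\xi-e_3)/r)$ for which $\varpi_f=r^{-5}\varpi_\phi((\xi-e_3)/r)$; it exists by \eqref{res}. The function $\sigma$ is the push-forward of $|\xi|^2\varpi_f$ under $\log|\xi|$. It is supported in $|s|\lesssim r$, and
$$\|\sigma\|_{L^1}\lesssim r^{-2},\quad\int\sigma=\int e^{-2s}\sigma=0,\quad\int e^{2s}\sigma=\int(|\xi|^2-1)^2\varpi_f=4\int\xi_3^2\varpi_\phi+O(r).$$
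Hence $\sigma=\psi''-2\psi'$, with $\psi$ supported in $|s|\lesssim r$ and $\|\psi\|_{L^1}\lesssim1$. Since $\int e^{2s}\sigma=8\int e^{2s}\psi$, we have $\int\psi\ge c$ for small $r$.

Put $E=\psi*(2\kappa-\kappa')$. As $-\beta\le\kappa'/\kappa\le1$ and $|\kappa''|\le C_\beta\kappa$, we have $2\kappa-\kappa'\simeq\kappa$ and $E=(\int\psi)(2\kappa-\kappa')+O_\beta(r\kappa)$. It suffices to take $r$ small.
\end{proof}

The second profile creates energy at new frequencies.

\begin{lemma}\label{seed}
There are $f_0,f_1\ne0$ with $\hat f_l\in C_c^\infty(B(e_3,1/100))$, disjoint compact intervals $\Sigma_0<\Sigma_1$ in $(-\frac1{10},\frac1{10})$ containing the supports of $e_{f_0},e_{f_1}$, and $\eta_0>0$ such that the following holds. For $p=\alpha(f_0+\eta f_1)$, with $0\le\eta\le\eta_0$ and $0<\alpha\le1$,
\begin{align*}
\sqrt{e_{p+n(p)}}&\ge\alpha(\eta+\alpha^4/2)\sqrt{e_{f_1}}+c\alpha^5&&\text{on }\Sigma_1,\\
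e_{p+n(p)}-e_p&\ge-C\alpha^61_{\Sigma_0}&&\text{off }\Sigma_1.
\end{align*}
\end{lemma}

\begin{proof}
Let $\hat f_0$ be positive on $B(e_3,r)$ and zero elsewhere, with $r=10^{-3}$. Take orthogonal vectors $\zeta_1,\zeta_3$ of length $0.9r$ with sum $0.9\sqrt2\,re_3$. The frequencies $e_3+\zeta_1,e_3,e_3+\zeta_3,e_3,e_3$ are resonant with $\xi=e_3+\zeta_1+\zeta_3$, and $|\xi|>1+r$. The integrand in \eqref{res} is nonnegative, so $\widehat{n(f_0)}(\xi)\neq0$.

Thus $e_{n(f_0)}\ge c$ on an interval $\Sigma_1$ lying to the right of $\Sigma_0=\operatorname{supp}e_{f_0}$. Put $\hat f_1=\vartheta(\log|\xi|)\widehat{n(f_0)}$, where $0\le\vartheta\le1$ is a nonzero bump function supported in $\Sigma_1$. On $\Sigma_1$,
$$\sqrt{e_{p+n(p)}}\ge\alpha(\eta\vartheta+\alpha^4)\sqrt{e_{n(f_0)}}-C\alpha^5\eta,$$
which gives the first inequality. The second follows by expanding the square.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cascade}]
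We first construct $p_k$ and auxiliary densities $\mathsf e_k$. A \emph{step} with $p_k$ is allowed if $\mathsf e_k\ge e_{p_k}$, and it produces
\begin{equation}\label{rec}
\sqrt{\mathsf e_{k+1}}=\Big(\sqrt{\mathsf e_k+e_{p_k+n(p_k)}-e_{p_k}}-2\zeta\Big)_+ .
\end{equation}
We may also decrease $\mathsf e_k$ at will. A stage has $\lx a^{-4}$ steps and $\mathsf e_k\lx a^2$. So the term $2\zeta$ costs $\lx a^{2+1/8}$ per stage. All lower bounds below are larger than $j^{-C}a^2$, so errors $O(a^{2+c})$ are absorbed in them.

Put $x=s-j$ and $S=2\log j$. Let $\kappa,E,f,\sigma$ be as in Lemma \ref{pump}, with $\beta$ chosen below. We show by induction that at the beginning of stage $j$
\begin{equation}\label{low}
a^{-2}\mathsf e\ge E(x)+j^{-1}1_{x\le0}\qquad\text{for }|x|\le S+1 .
\end{equation}
At that moment we replace $\mathsf e$ by its minimum with $Ca^2\min(1,(S+2-|x|)_+)$. The latter function is also the initial density of stage $j_0$.

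\emph{Seeding.} A seeding at height $h$ is the succession of steps $\alpha(f_0+\eta f_1)^h$, where $\eta=0,\alpha^4/2,\alpha^4,\dots$ increases to about $\eta_0$ and the number of steps is a multiple of $K$. Suppose $a\lx\alpha$, so that $\zeta\ll\alpha^5$. By Lemma \ref{seed} and \eqref{rec}, each step guarantees the condition $\mathsf e\ge e_p$ on $h+\Sigma_1$ for the next one. Hence the seeding is allowed if $\mathsf e\ge C\alpha^2$ on $h+\Sigma_0$. It removes at most $C\alpha^21_{h+\Sigma_0}$, adds at least $c\alpha^2e_{f_1}(\cdot-h)$, and contributes $O(1)$ to \eqref{phase}.

Since $\Sigma_1$ lies to the right of $\Sigma_0$, there are absolute constants $c_0,d>0$ with this property: a bounded number of seedings at heights near $h\ge j$ turns a portion $A1_{[j-1,h]}$ of the density into $c_0A1_{[j-1,h+d]}$. We iterate this, starting from the portion $a^2j^{-1}1_{-1\le x\le0}$ in \eqref{low}. It becomes
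$$c\,a^2j^{-1}e^{-\beta_0S}1_{-1\le x\le S+4},$$
with an absolute $\beta_0>0$. We choose $\beta=\beta_0+1$. Then
\begin{equation}\label{edge}
\kappa(S)\ll j^{-1}e^{-\beta_0S},\qquad\kappa(-S)\le j^{-2}.
\end{equation}

\emph{Transport.} For $0\le\tau\le1$ let $\kappa_\tau=1_{[-S,S]}\int_0^\tau\kappa(\cdot-\tau')d\tau'$. The function $\sigma*\kappa_\tau$ equals $E(x-\tau)-E(x)$ for $|x|\le S-1$, vanishes for $|x|\ge S+1$, and is $O(\kappa(\pm S))$ for $|x\mp S|\le1$.

A step $p=\alpha f^{j+h}$ adds at least $\alpha^6\sigma(x-h)$ to the density. We take $\alpha^2=c_1a^2\kappa(h)$ and realize the increment $a^2\sigma*\kappa_\tau$ as a Riemann sum. Namely, we discretize $\tau$ and $h\in[-S,S]$ with mesh $\varsigma\simeq a^{1/10}$. For each successive $\tau$ and each $h$ we perform $a^2\varsigma^2\kappa(h-\tau)\alpha^{-6}$ steps, rounded down to a multiple of $K$. The error is $O(a^{2+c})$. By \eqref{edge} we have throughout
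$$a^{-2}\mathsf e\ge E(x-\tau)+(j^{-1}-Cj^{-2})1_{x\le-1}\qquad\text{for }-S-1\le x\le S+4 .$$
So all steps are allowed if $c_1$ is small, and \eqref{phase} holds because $\kappa(h-\tau)\lesssim\kappa(h)$. At $\tau=1$ we obtain \eqref{low} for $j+1$, since $a_{j+1}^2/a_j^2\le1-\frac12j^{-1/2}$.

\emph{The reservoir.} The $\mathsf e_k$ are uniformly Lipschitz. Indeed $X\mapsto(\sqrt X-2\zeta)_+^2$ is $1$-Lipschitz and $\sum_k\alpha_k^6\lesssim1$. Mollifying $(\sqrt{\mathsf e_k-e_{p_k}}-a^{21})_+$ at scale $a^{50}$, we get a smooth $R_k$ with $R_k^2\le\mathsf e_k-e_{p_k}\le R_k^2+a^{20}$. Define
$$\hat\rho_k(\xi)=R_k(\log|\xi|)\,|\xi|^{-5/2}\chi_0(\xi/|\xi|)\,e^{iA(\xi_1/N)^2},$$
where $\chi_0$ is smooth, supported in $0.5\le\theta_3\le0.6$, and normalized so that $e_{\rho_k}=R_k^2$.

This Fourier support is disjoint from those of $p_k$ and $n(p_k)$. So the densities add, and \eqref{rec} gives (iii). After rescaling by $N$, dispersion gives $\|e^{it\Delta}\rho_k\|_{L^\infty}\le q_1^C\langle t\rangle^{-1}\langle t-A\rangle^{-1/2}$, with $C$ independent of $A$. Taking for $A$ a large power of $q_1$ proves (ii).
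\end{proof}

\section{The Linearized Flow near a Focus}\label{s:lin}

For $k\in\mathcal S_j$ let $l\in\{0,\dots,K-1\}$ be the position of $k$ in its group. We define the focusing times by
$$t_1=N_{j_0}^{-3/2},\qquad t_{k+1}-t_k=\tau_k=4^lj^{11}N^{-1},\qquad T=\lim t_k .$$
Then $T-t_k\lx a^{-4}N^{-1}$. We put
$$\mu_k=e^{h_k},\qquad J_k=[t_k-N^{-3/2},t_k+N^{-3/2}],\qquad P_k=1_{J_k}(t)\,\iota_ke^{i(t-t_k)\Delta}p_k,$$
and $\omega(x)=\min(x,x^{-1/3})$, $\tilde\omega(x)=\min(x,x^{-2/5})$.

An error $r$ which crosses the focus radiates through $\NN'(P_k)r=3|P_k|^4r+2|P_k|^2P_k^2\bar r$. We show that most of this radiation is regular and travels in one of two opposite cones.

\begin{proposition}\label{lin}
For every $\gamma>0$ there are a cone $\Gamma=\{\xi_3\ge\gamma_0|\xi|\}$, with $0<\gamma_0<1/2$, and a convex set $\mathcal K\ni0$ of functions whose Fourier transforms form a compact subset of $C_c^\infty(\operatorname{int}\Gamma)$, such that the following holds for large $j$.

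Let $g$ be any metric which is Euclidean on $\{|x|<2\}$. Let $k\in\mathcal S_j$, $\mu=\mu_k$, and let $r$ be a smooth linear solution with $|r|_\La\le A(\mu/\La)^{1/3}$ for all $\La$. Then $G=\NN'(P_k)r$ satisfies $\int|G|_\La dt\lesssim A\alpha_k^4\,\omega(\La/\mu)$, and
$$-i\int_{J_k}e^{-i(t-t_k)\Delta_g}G\,dt=\iota_k(z+\overline{z'})+R,$$
where $z,z'\in A\alpha_k^4\mathcal K^{h_k}$ and
$$|R|_\La\le A\alpha_k^4\big(\gamma\,\tilde\omega(\La/\mu)+C\mu^{-1/4}\omega(\La/\mu)\big).$$
The function $z$ depends continuously on $r$.
\end{proposition}

\begin{proof}
We translate, dilate by $\mu$, and normalize $A=\alpha_k=1$. Frequencies and $\La$ are now measured in units of $\mu$. The function $G$ is supported in a flat ball of radius comparable to $\mu$. We only use interior estimates in that ball, so the constants do not depend on $g$.

The coefficients of $\NN'(P_k)$ and their derivatives are $O(\langle t\rangle^{-6}\langle x/\langle t\rangle\rangle^{-\infty})$. The dyadic spectral pieces of $r$ satisfy $\|r_\la\|_{L^2}\lesssim\la^{-4/3}$. In the flat ball, the sum of the pieces with $\la\le1$ is bounded in $L^\infty$, and its second derivatives are bounded in $L^2$.

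For $\la\ge1$ we use the Morawetz identity
$$\frac d{dt}\Im\int\bar r_\la X\cdot\nabla r_\la=2\Re\int\partial_lX_m\,\partial_l\bar r_\la\,\partial_mr_\la-\frac12\int(\Delta\operatorname{div}X)|r_\la|^2,$$
where $X$ is $x/\langle x\rangle$ cut off at scale $\mu$. On each unit time interval, and on the support of $P_k$, it gives $\iint\langle x\rangle^{-3}|\nabla r_\la|^2\lesssim(\la+\la^2/\mu)\|r_\la\|_{L^2}^2$. Therefore $G_\la=\NN'(P_k)r_\la$ satisfies
$$\|\langle t\rangle G_\la\|_{L^1H^1}\lesssim\la^{-1/3}(\la^{-1/2}+\mu^{-1/2}),\qquad\|\langle t\rangle G_\la\|_{L^1H^2}\lesssim\la^{2/3}.$$
We bound $|G_\la|_\La$ by $\|G_\la\|_{H^1}$ if $\la\ge\La$, and by $\La^{-1/2}\|G_\la\|_{H^{3/2}}$ otherwise. Summing in $\la$,
\begin{equation}\label{Gb}
\int\langle t\rangle|G|_\La dt\lesssim\La^{-1/2}+\mu^{-1/4}\La^{-1/3}\qquad(\La\ge1).
\end{equation}
For $\La\le1$ we use $|G|_\La\le\La\|G\|_{L^2}$. Since $r$ is bounded in $L^2+L^\infty$, we also have $\|G\|_{L^1_{t,x}}\lesssim1$, and $\|\langle x\rangle^mG(t)\|_{L^1}\le C_{m,L}$ for $|t|\le L$.

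Let $0\le\Psi_+\le1$ be smooth and compactly supported in $\{\xi_3>0\}$. Put $\Psi_-(\xi)=\Psi_+(-\xi)$ and
$$G'=G-1_{|t|\le L}(\Psi_++\Psi_-)(D)G.$$
Then $G'$ satisfies \eqref{Gb} with the same constant. We can make $\|G'\|_{L^1L^2}$ smaller than any $\gamma'$ by taking $L$ large and $\Psi_+=1$ on a large compact set. Indeed, large times and large frequencies are controlled by \eqref{Gb}. The remaining frequencies form a set of small measure, and $\hat G$ is bounded in $L^1_tL^\infty_\xi$. For small $\gamma'$ we have $C\min(\gamma'\La,\La^{-1/2})\le\gamma\tilde\omega(\La)$, so $G'$ contributes to $R$.

Finally define $z$ and $\overline{z'}$ as $-i\int_{-L}^Le^{-it\Delta}\Psi_\pm(D)G\,dt$. Replacing $e^{-it\Delta_g}$ by $e^{-it\Delta}$ here costs $O(N^{-\infty})$, by \eqref{eucl}. We take $\mathcal K=\{z:\operatorname{supp}\hat z\subset\operatorname{supp}\Psi_+,\ \|\hat z\|_{C^m}\le C_m\ \forall m\}$, with suitable $C_m$.
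\end{proof}

For $k\in\mathcal S_j$ we set $\mathcal K_k=j\,a^{21/4}\mathcal K^{h_k}$. Its elements are $j$-regular and satisfy
\begin{equation}\label{zsmall}
\sup|\xi|^{5/2}|\hat z(\xi)|\lx a^{1/8}\zeta .
\end{equation}

\section{The Metric and its Optical Elements}\label{s:metric}

\subsection{The background geometry}
Write points of $\mathbb H^3$ as $x=(y,\varrho)\in\R^2\times(0,\infty)$, with metric $(dy^2+d\varrho^2)/\varrho^2$. The inversion $x\mapsto(y',\varrho')=x/|x|^2$ is an isometry which preserves the cone $\mathcal C=\{|y|<\varrho\}$. Let $\mathcal T$ be the solid torus $\mathcal C/(x\sim e^6x)$.

Let $Y$ be the union of the unit discs $Y_\pm$ centred at $(\pm5,0)$ and of the disc $Y_0$ with centre $y_0=(0,5)$ and radius $(1-\gamma_0^2/4)^{1/2}$. The vertical geodesics over $Y$, and their images under the inversion, cross $\partial\mathcal T$ in six disjoint discs. We join these discs in pairs by three handles with coordinates
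$$(y,s),\qquad y\in Y,\quad-\log|y|\le s\le10+\log|y|.$$
For $s\le1$ a handle continues the vertical geodesics, with $s=-\log\varrho$. For $s\ge9$ it continues their images, with $y=y'$ and $s=10+\log\varrho'$. In both ends the hyperbolic metric has the form $ds^2+G(y,s)$, where $G$ is a metric in $y$.

For $3\le s\le7$ the two handles over $Y_\pm$ carry the metric
$$(1+\phi(y)\vartheta'(s))^2ds^2+dy^2.$$
Here $\vartheta$ increases from $0$ to $1$ on $[4,6]$, and the \emph{mask} $\phi\in C_c^\infty(Y_+\cup Y_-)$ is to be chosen. In the handle over $Y_0$ we replace the part $3<s<7$ by the Euclidean ball $\{|x|<2\}$. It is attached by $x=(s-5)\theta$, where $\theta\in\mathbb S^2$, $(\theta_1,\theta_2)=y-y_0$ and $\theta_3>0$. In the remaining parts we interpolate smoothly, keeping the form $ds^2+G$.

The result is an orientable open handlebody, so it embeds in any ball of $M^3$. All the waves below live in a fixed compact subset of it. We keep the metric near that subset and extend it to $M^3$ independently of $\phi$.

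In a compact subset of $Y_+$ choose squares $\Pi_i$, $i\ge0$, of side $c(1+i)^{-2}$, and squares $Y^j$ of side $cj^{-2}$, all with disjoint doubles. On the \emph{plateau} $\Pi_i$ we set $\phi=2^{-i}$, and we cut $\phi$ off within the double. This defines a smooth function. We divide $Y^j$ and $-Y^j$ symmetrically into square \emph{boxes} of side $r=q_4^{-2}$. They are reserved for stage $j$, and every element constructed below gets its own boxes. Fewer than $q_4^3$ boxes will be needed.

\subsection{Beams and passes}
Let $j^{-4}N\le\la\le j^4N$. We construct approximate solutions of $(\Delta_g+\la^2)V=0$, with remainders measured in $\|\cdot\|_{L^2}+\la^{-2}\|\cdot\|_{H^2}$.

An \emph{amplitude} is a function $b(y)$, supported in a fixed large compact set $Y'\subset Y$, with $\|b\|_{L^2}\le q_4^C$ and with derivatives of each order bounded by $N^{o(1)}$. In a handle, away from $\{|x|<1\}$, it defines the \emph{beam}
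$$\mathcal B[b]=e^{i\la(s+\phi(y)\vartheta(s))}(\det G)^{-1/4}b(y).$$
If the derivatives of $\la\phi$ are $N^{o(1)}$ on $\operatorname{supp}b$, direct computation gives $(\Delta_g+\la^2)\mathcal B[b]=O(N^{o(1)})$. At the two ends the beam equals $\varrho^{1-i\la}b$ and $e^{i\la(10+\phi)}\varrho'^{\,1+i\la}b$.

Fix cutoffs $\vartheta_-(s)$, which falls from $1$ to $0$ on $[0,1]$, and $\vartheta_+(s)$, which rises from $0$ to $1$ on $[9,10]$. Fix also $\chi_Y\in C_c^\infty(Y)$ equal to $1$ on $Y'$. Let $F_\vk$ be the unitary operator
$$F_\vk b(y)=\frac\vk{2\pi i}\int_{\R^2}e^{-i\vk y\cdot\eta}b(\eta)\,d\eta .$$
The next lemma describes a \emph{pass}: the beam enters $\mathcal T$, turns $\nu$ times, and leaves Fourier transformed.

\begin{lemma}\label{pass}
Let $\nu\in\mathbb N$, $\epsilon=e^{-6\nu}$, and suppose $\vk=2\la\epsilon\in[q_5^{1/2},q_5^2]$. Let $b$ be an amplitude and $\tilde b=\chi_YF_\vk b$. There is a function $U$, supported in $\mathcal T$ and the ends of the handles, such that $|U|\le N^{3/5+o(1)}$ and
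$$(\Delta_g+\la^2)U=[\Delta_g,\vartheta_+]\big(\varrho'^{\,1+i\la}F_\vk^{-1}\tilde b\big)+e^{6i\nu\la}[\Delta_g,\vartheta_-]\big(\varrho^{1-i\la}\tilde b\big)+O(\la q_5^{-1}).$$
\end{lemma}

\begin{proof}
With $\la'=\sqrt{\la^2-1}$, the Poisson integral
$$U_0(x)=\frac{i\vk}{2\pi}\int\Big(\frac\varrho{\varrho^2+|y-\epsilon\eta|^2}\Big)^{1+i\la'}\tilde b(\eta)\,d\eta$$
solves $(\Delta_{\mathbb H^3}+\la^2)U_0=0$. We consider it on the union of $\mathcal C$, of the entrance tubes $\{y'\in Y,\ \varrho'\ge e^{-1}\}$, and of the exit tubes $\epsilon\{y\in Y,\ \varrho\ge e^{-1}\}$. This set maps to $M^3$ by a local isometry, and $\varrho\simeq|x|$ on it. Note that $\epsilon=N^{-1+o(1)}$.

For $|x|\simeq1$ the Poisson kernel equals $\varrho'(1-2\epsilon\eta\cdot y'+O(\epsilon^2))^{-1}$. Hence
$$U_0=\varrho'^{\,1+i\la}\big(F_\vk^{-1}\tilde b(y')+O(N^{-1+o(1)})\big).$$
At the point $\epsilon(y,\varrho)$, with $\varrho\simeq1$, the substitution $\eta=y+\varrho u$ and stationary phase give
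$$U_0=\frac{i\vk}{2\pi}\epsilon^{-1-i\la'}\varrho^{1-i\la'}\int\frac{\tilde b(y+\varrho u)\,du}{(1+|u|^2)^{1+i\la'}}=\epsilon^{-i\la}\varrho^{1-i\la}\big(\tilde b(y)+O(N^{-1+o(1)})\big).$$
Both expansions can be differentiated. For $\varrho\ge N^{-3/5}$ the bound on $|U_0|$ is immediate. For $c\epsilon\le\varrho\le N^{-3/5}$ the same stationary phase argument gives $|U_0|\le N^{1+o(1)}\varrho$.

It remains to cut off. Inserting the definition of $\tilde b$, we see that the $\eta$-gradient of the phase is $2\la'\epsilon\Theta-\vk y''$, where $y''\in Y'$ and
$$\Theta=\frac{y-\epsilon\eta}{\varrho^2+|y-\epsilon\eta|^2}.$$
Let $\mathcal O$ be the union of $\{|y|\le\varrho/2,\ \epsilon\le|x|\le1\}$ and of slightly thinner entrance and exit tubes, continued until they meet this set. Outside $\mathcal O$ we have $|\Theta-y''|\gtrsim\max(1,|x|^{-1})$ for $c\epsilon\le|x|\le C$. Indeed, for small $|x|$ we have $|y-\epsilon\eta|\gtrsim|x|$ there, and for $|x|\simeq1$ we have $\Theta=y'+O(\epsilon)$.

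Repeated integration by parts shows that, in this region, $U_0$ is $O(\vk^{-\infty})$ and its $m$-th derivatives are $O(\la^m\vk^{-\infty})$. We multiply $U_0$ by $\vartheta_\pm$ and by a cutoff with bounded derivatives, supported in $c\epsilon\le|x|\le C$ and equal to $1$ on $\mathcal O$. Summing over the $O(j)$ sheets gives $U$.
\end{proof}

An \emph{itinerary} is a sum $V_\la$ of at most $q_4^C$ passes and beams, the beams being cut off by $1-\vartheta_--\vartheta_+$. The amplitudes delivered by the passes should equal those starting the beams, and conversely. The differences are called \emph{mismatches}, except at declared \emph{free ends}. By Lemma \ref{pass},
\begin{equation}\label{itin}
(\Delta_g+\la^2)V_\la=\text{commutators at the free ends}+O\Big(\la\sum\|\text{mismatch}\|_{L^2}+\la q_5^{-c}\Big).
\end{equation}
We may therefore compute with amplitudes alone. A pass followed by a beam acts as
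$$b\longmapsto e^{i\la(6\nu+10)}e^{i\la\phi}F_\vk b .$$
A scalar factor $e^{i\la\ell}$ is called a \emph{length} $\ell$. A pass has length at most $2j$. Unless otherwise stated we fix $\epsilon\simeq q_5/N$.

\subsection{Optical elements}\label{ss:el}
On each box, $\phi$ will be the sum of two piecewise quadratic functions of size $N^{-1+o(1)}$. The first removes the phase with which the wave arrives. The second prepares the next pass. We describe amplitudes as they are between these two operations.

For convenience we describe masks and amplitudes as piecewise smooth functions. They are then multiplied by cutoffs which vanish within $q_5^{-C}$ of the edges of the pieces, those of the masks being $1$ on the support of those of the amplitudes. For large $C$ this adds mismatches $O(q_5^{-c})$. For each $m$ the $C^m$ norm of $\phi$ on $\pm Y^j$ is then $N^{-1+o(1)}$. Hence \emph{the full mask, and so the metric, is smooth}.

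The key point is that $\vk/\la=2\epsilon$ does not depend on $\la$. Thus a single mask produces a phase $e^{i\vk\Phi(y)}$ at all frequencies. For instance, the identity
$$F_\vk\big(e^{i\vk y_2\cdot y}b(y-y_1)\big)=e^{-i\vk y_1\cdot(y-y_2)}(F_\vk b)(y-y_2)$$
shows that linear masks send a wave from any box to any other. We therefore use coordinates centred on each box.

\emph{Lenses.} A \emph{channel} is a rectangle $R$ in a box, with sides at least $q_4^{-C}$. It \emph{carries} $c\in\mathbb C$ if the amplitude is $c|R|^{-1/2}1_R$. For a definite diagonal matrix $A$, completing the square gives
$$F_\vk\big(e^{i\vk y\cdot Ay/2}b\big)(y)=\pm e^{-i\vk y\cdot A^{-1}y/2}|\det A|^{-1/2}\big(e^{-iD\cdot A^{-1}D/2\vk}b\big)(A^{-1}y),$$
where $\pm$ is the sign of $A$. If the entries of $A^{\pm1}$ are at most $q_4^C$, the Fourier multiplier changes a normalized channel by $O(q_4^C\vk^{-1/8})$ in $L^2$. So one pass moves the content of any channel to any other, with a sign of our choice and mismatch $O(q_5^{-c})$.

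\emph{Wires.} We can do the same with any prescribed length $\ell\in[j^3,q_1^C]$. Indeed $F_\vk^2b=-b(-\cdot)$. Thus a channel steered to the plateau $\Pi_i$ reappears, after a second pass, in the symmetric box, with the extra length $2^{-i}$. Write $\ell$ as a multiple of the length of a pass plus a remainder less than $2j$. Expand the remainder in binary, to precision $2^{-3j}$. This takes $O(j)$ visits to plateaus, and lenses supply the remaining passes. We use wires to give equal lengths to parallel branches, unless a difference is specified.

\emph{Splitting and merging.} Cut a channel into strips of relative areas $c_l^2$. To say that it carries $c$ is to say that the strips carry $|c_l|c$. We can move the strips separately by wires, or assemble a channel from such strips.

\emph{Phases.} Divide the frequency range into \emph{bands} $B=[\la_B,\la_B+N/q_3)$. For $\la\in B$ and bounded $\theta$, the constant mask $\theta/\la_B$ multiplies a channel by $e^{i\theta}+O(j^4/q_3)$.

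\emph{Filters.} Place a \emph{profile} $b$, defined on the unit square, in a box. One pass puts a multiple of $\hat b(\vk ry)$ in a second box. Divide that box into sets $\Sigma_1,\Sigma_2,\dots$ made of vertical strips, and steer each set to its own output box. If $\hat b$ is concentrated in $\vk r\Sigma_l$ up to an $L^2$ error $\eta$, the profile reappears, reflected, in output $l$, with mismatch $O(\eta+q_5^{-c})$. The same construction in the opposite order brings such a profile from box $l$ to a common box.

\emph{Switches.} Put $D_i=2^{-i}N/q_3$ for $0\le i\le i_*$, where $D_{i_*}\simeq N^{1/3}$. For $\la\in B$ and $i\ge1$ let $d_i(\la)\in\{0,1\}$ be the parity of $\lfloor(\la-\la_B)/D_i\rfloor$. Call $\la\in B$ \emph{good} if its distance to $\la_B+D_i\Z$ is at least $q_2^{-1/3}D_i$ for all $0\le i\le i_*$.

\begin{lemma}\label{switch}
The following elements exist, have length $O(j^3)$, and can also be built in the opposite order.
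\begin{itemize}
\item[(a)] A switch sending a channel, at every good frequency, to an output channel labelled by its band, with relative mismatch $O(q_4^{-c})$.
\item[(b)] For given $B$ and $i$, a switch sending a channel, at every good $\la\in B$, to an output channel labelled by $d_i(\la)$, with relative mismatch $O(q_2^{-c})$.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases we turn the channel into a profile, apply a filter, and turn each output back into a channel. We round $q_2$ and $q_4$ to multiples of $4$.

(a) Let $b$ be the step function which agrees with $\sqrt2\cos(2\pi q_4y_1)$ at the midpoints of $q_4^2$ equal strips. It is obtained at all frequencies by splitting and by wires with signs. Up to $O(q_4^{-1/4})$, $\hat b$ is concentrated in $\big||\xi_1|-2\pi q_4\big|\le q_4^{1/2}$. Take $\Sigma_B=\{y:\pi q_4/(\epsilon r|y_1|)\in B\}$. Then $\vk r\Sigma_B=\{\xi:2\pi q_4\la/|\xi_1|\in B\}$ contains this region for good $\la\in B$.

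(b) Put $\theta=\pi(\la-\la_B)/D_i$. Split the channel into $q_2$ equal strips. Give the $l$-th strip the extra length $l\pi/D_i\le1$ and a suitable phase. This yields the profile equal to $e^{il\theta}$ on the $l$-th strip, and complementary lengths and phases undo it. Summing the geometric series, we find that up to $O(q_2^{-1/4})$ its Fourier transform is concentrated in
$$\operatorname{dist}(\xi_1/q_2,\theta+2\pi\Z)\le q_2^{-1/2},\qquad|\xi_1|\le q_2^2 .$$
Since $\operatorname{dist}(\theta,\pi\Z)\ge q_2^{-1/3}$ and $\la/\la_B=1+O(j^4/q_3)$, it suffices to sort the strips by the parity of $\lfloor2\epsilon r\la_By_1/(\pi q_2)\rfloor$.
\end{proof}

We can now compensate for dispersion.

\begin{lemma}\label{chirp}
Let $0<\tau\lx N^{-1}$ and $j^6\le\ell\le q_1^C$. For each band $B$ there is an element which multiplies a channel, at every good $\la\in B$, by $e^{i\la\ell}e^{i\tau(\la-\la_B)^2}$, with relative mismatch $O(q_2^{-c})$.
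\end{lemma}

\begin{proof}
We have $0\le\la-\la_B-\sum_{i\ge1}d_iD_i\lesssim N^{1/3}$. Therefore
$$\tau(\la-\la_B)^2=\sum_i2\tau D_i(\la-\la_B)d_i-\sum_{i,l}\tau D_iD_l\,d_id_l+O(N^{-1/3+o(1)}).$$
For a term of the first sum we switch on $d_i$, give the branch $d_i=1$ the extra length $2\tau D_i\le1$ and a phase, and switch back. For a term of the second sum we use two nested switches and a phase. There are $O(j^2)$ terms, of total length $O(j^5)$. A final wire brings the length to $\ell$.
\end{proof}

\section{Refocusing of Linear Waves}\label{s:refocus}

For $\mathbf z=(z_k)\in\prod_k\mathcal K_k$ put $w_k^+=w_k+n(p_k)+z_k$.

\begin{proposition}\label{refocus}
There are points $x_k$, with $|x_k|\le N^{-1+o(1)}$, and a continuous map $\mathbf z\mapsto g$ into the smooth metrics of Section \ref{s:metric}, such that for $k\in\mathcal S_j$:
\begin{itemize}
\item[(a)] The function $X_k(t)=e^{i(t-t_k)\Delta_g}\iota_kw_k^+-1_{t\ge t_{k+1}}e^{i(t-t_{k+1})\Delta_g}\iota_{k+1}w_{k+1}$ satisfies
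$$\big\|X_k-\iota_ke^{i(t-t_k)\Delta}w_k^+-1_{t<t_{k+1}}\iota_{k+1}e^{i(t-t_{k+1})\Delta}w_{k+1}\big\|_{S([t_k,T])}\le q_2^{-c}.$$
\item[(b)] If $l\in\mathcal S_j$, $z\in\mathcal K_k$, $z'\in\mathcal K_l$ and $N^{-1}\le t\le\tau_k/3$, then
$$|\langle e^{it\Delta_g}\iota_kz,\iota_lz'\rangle|\le q_2^{-c}N^{-2}.$$
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: leaving and entering the focus.} Reserve for $k$ two boxes with centres $\pm y_k$, and set $x_k=(2\epsilon y_k,0)$. Let $w$ be $j$-regular with Fourier support in $\Gamma$. Write $e^{it\Delta}w(\cdot-x_k)=\int e^{-it\la^2}W_\la\,d\la$. For $1\le|x|\le2$, stationary phase on the sphere gives $W_\la=e^{i\la|x|}A_++e^{-i\la|x|}A_-$, where
$$A_\pm=\pm\frac\la{4\pi^2i|x|}\big(e^{-ix_k\cdot\xi}\hat w\big)\big(\pm\la x/|x|\big)+O(N^{-5/2+o(1)}).$$
Here $(\det G)^{-1/4}=\theta_3^{1/2}/|x|$. So these two terms are beams in the two halves of the handle over $Y_0$, one leaving the ball and one entering it. Up to a constant, a sign and a fixed length, their amplitude is
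$$\la^{-3/2}e^{-i\vk y_k\cdot(y-y_0)}b_w(\la,y),\qquad b_w=(2\pi)^{-3/2}\theta_3^{-1/2}\la^{5/2}\hat w(\la\theta).$$
Note that $\|b_w(\la,\cdot)\|_{L^2}^2=e_w(\log\la)$.

The operator $F_\vk$ takes this amplitude to the box at $-y_k$, and $F_\vk^{-1}$ takes it to the box at $y_k$. Moreover $F_{m\vk}F_\vk b=-m\,b(-m\,\cdot)$. We take $m\in e^{6\mathbb N}$ to be a large constant times $q_4^2$. Then two passes form a reduced image of the outgoing $b_w$ in a box. Likewise, two passes turn a reduced image of $b_w$ into the incoming beam.

Divide $Y_0$ into square \emph{pixels} of side $1/q_2$. A \emph{cell} is a pair consisting of a pixel and a band. We replace $b_w$ on each cell by $\eta(\la)$ times its value at $\la_B$ and at the centre of the pixel. Here $0\le\eta\le1$ is supported in the good frequencies, equals $1$ outside a fraction $O(jq_2^{-1/3})$ of each band, and satisfies $|\partial_\la^m\eta|\lesssim N^{-m/4}$. By $j$-regularity, this replacement costs $O(q_2^{-c})$ in $L^2(dy\,d\la/\la)$. The image of each pixel is now a channel.

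\emph{Step 2: the network from $x_k$ to $x_{k+1}$.} We send each pixel through a band switch, and then each cell through a wire of length $\la_B\tau_k$. This first part is independent of $\mathbf z$ and works for every outgoing wave. To \emph{park} a channel means to send it into a wire of length $a^{-5}$ with a free end.

Fix a band $B$ and omit the factor $\eta$. Select the cells on which the sampled value of $b_{w_k+n(p_k)}$ has modulus at least $a^{1/16}\zeta$, and park the others. Let $c_l$ be the contents of the selected cells for the actual wave $w_k^+$. By \eqref{zsmall}, $|c_l|\ge q_2^{-C}$, and $\arg c_l$ has a bounded determination which is continuous in $z_k$.

Let $c_l'$ be the contents of the cells for $w_{k+1}$. We drop those smaller than $q_2^{-2}$, at a cost $O(q_2^{-1})$. If none remains, we park the whole band. Otherwise Proposition \ref{cascade}(iii) and \eqref{zsmall} give
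$$\Big(\sum|c_l|^2\Big)^{1/2}\ge\Big(\sum|c_l'|^2\Big)^{1/2}+\zeta/2 .$$
We remove the phases of the $c_l$ and merge the selected cells into one channel. We split off a channel carrying $(\sum|c_l'|^2)^{1/2}$ and park the rest. To this channel we apply Lemma \ref{chirp} with $\tau=\tau_k$. We then split it, with the right phases, into cells carrying the $c_l'$. Reversed band switches return the cells to their pixels, and two passes form the beam entering the ball towards $x_{k+1}$.

Since $\la_B\tau_k\gtrsim j^7$, we can choose $\ell$ in Lemma \ref{chirp} so that the total length from focus to focus is $2\la_B\tau_k$. With one more constant phase, the total multiplier is $e^{i\tau_k\la^2}$.

For each good $\la$ we have now an itinerary $V_\la$ with total mismatch $O(q_2^{-c})$. Indeed, it uses $O(j^2)$ digit switches, at most $q_2^C$ phases and band switches, and at most $q_4^C$ passes. Only some phases and some widths of strips depend on $z_k$, and they do so continuously. Since the masks of stage $j$ tend to zero in $C^\infty$ uniformly, the map $\mathbf z\mapsto g$ is continuous.

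\emph{Step 3: return to the time variable.} Translate time so that $t_k=0$. Let $V(t)=c\int e^{-it\la^2}\la^{-3/2}V_\la\,d\la$, with $c$ the constant from Step 1, where the first and last beams are cut off by $1-\chi$. Put
$$Z=1_{t\ge0}\,\iota_ke^{it\Delta}w_k^++V+1_{t<\tau_k}\,\iota_{k+1}e^{i(t-\tau_k)\Delta}w_{k+1}.$$
The function $V$, and the commutators with $\chi$ of the two other terms, are superpositions of polynomial size of integrals
$$\int e^{i(\la\ell-t\la^2)}A(\la)\,d\la,\qquad|\ell|\lesssim a^{-5},\quad|\partial_\la^mA|\lesssim N^{C-m/4}.$$
To see this, note that the digits are constant on each component of $\operatorname{supp}\eta$, and that $\partial_\la\vk=N^{-1+o(1)}$. Such an integral is $O(N^{-\infty})$ when $|\ell-2\la t|\ge1$. This has three consequences.
\begin{itemize}
\item $Z=O(N^{-\infty})$ at the time $t_-=-a^{-6}N^{-1}$.
\item The free ends of parked channels contribute $O(N^{-\infty})$ for $t\le T-t_k$, because $\la(T-t_k)\lx a^{-4}$.
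\item The commutator with $\chi$ of the first term of $Z$ reduces to the integral of its outgoing part. That of the last term reduces to the integral of its incoming part. These cancel the two remaining free ends of $V$, up to mismatches.
\end{itemize}
By \eqref{itin} we obtain, on $I=[t_-,T-t_k]$,
$$(i\partial_t+\Delta_g)Z=i\delta_0\,\iota_kw_k^+-i\delta_{\tau_k}\,\iota_{k+1}w_{k+1}+\int e^{-it\la^2}\mathcal E_\la\,d\la+O(N^{-\infty}),$$
with $\int\|\mathcal E_\la\|_{(N)}^2d\la\le q_2^{-c}N^2$. We apply Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality. Since $N|I|\le q_1^C$, the integral term has norm $O(q_2^{-c})$ in $L^1(I;\|\cdot\|_{(N)})$. By \eqref{str2}, $Z-1_{t\ge0}X_k$ is $O(q_2^{-c})$ both in $L^\infty(I;\|\cdot\|_{(N)})$ and in $S(I)$.

Finally, Lemma \ref{pass} gives $|V|\le N^{1/10+o(1)}$. Hence $\|V\|_{S(I)}\le N^{-3/20+o(1)}$, which proves (a).

For (b) we repeat this argument for the outgoing wave $z$. We use only the first part of the network, and we declare free the ends of the wires of length $\la_B\tau_k$. They contribute $O(N^{-\infty})$ for $t\le\tau_k/3$. Thus $e^{it\Delta_g}\iota_kz=\iota_ke^{it\Delta}z+V+O_{L^2}(q_2^{-c}N^{-1})$. The function $V$ vanishes on $\{|x|<1\}$, where $\iota_lz'$ is concentrated. The Euclidean term is handled by \eqref{eucl}, since $\|z'\|_{L^1}\le N^{-5/2+o(1)}$.
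\end{proof}

\begin{rem}\label{all}
The proposition holds simultaneously for all the sequences of Proposition \ref{cascade} with $j_0\ge j_*$, the parameter $\mathbf z$ ranging over the product of all their parameter sets. Indeed at most $j$ of them have a stage $j$, and we give them different boxes.
\end{rem}

\section{Blow-up for the Quintic NLS on $M^3$}\label{s:proof}

The constants are chosen in the following order. First comes $\gamma$, depending only on $C_0$. It determines $\Gamma$, $\mathcal K$ and the background metric. Then comes $K$, and finally $j_*$.

Let $I_j$ be the time interval from the left end of the first window $J_k$ of stage $j$ to that of stage $j+1$. Thus $|I_j|\lx a^{-4}N^{-1}$. Put $\uN_j=j^{-3}N_j$ and
$$\Omega_j(\La)=\sum_{j_0\le i\le j}a_i^{5/4}\,\omega(\La/\uN_i).$$
This will be the frequency envelope of the error. It satisfies
\begin{gather}
\Omega_j(\La)\le Ca^{5/4}(\uN/\La)^{1/3},\label{env1}\\
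\sum_\La\min\big\{|I_j|^{1/4}\La^{1/2},(1+\La|I_j|)^{1/4}\big\}\,\Omega_j(\La)\lx a^{1/4},\label{env2}
\end{gather}
with an absolute constant in \eqref{env1}. To check \eqref{env2}, note that a term with $i\ge j/4$ contributes $\lx a_i^{5/4}(1+a^{-1}e^{(i-j)/4})\lesssim a^{1/4}$. A term with $i<j/4$ contributes $\lesssim(N_i|I_j|^{1/2})^{1/3}\le N^{-c}$.

\subsection{The approximate solution}
Fix $\mathbf z$ and the corresponding metric. Let $P=\sum_kP_k$, and let $v$ solve the linear problem
$$(i\partial_t+\Delta_g)v=\NN(P)+i\sum_k\delta_{t_k}\iota_kz_k,\qquad v(0)=e^{-it_1\Delta_g}\iota_1w_1 .$$
By Proposition \ref{cascade}(i), $\|P\|_{S(I_j)}\lx1$, and $\|P(t)\|_{(N)}\lx a$ on $I_j$.

\begin{proposition}\label{app}
Let $Q=v-P$. For $t\in I_j$ and $k\in\mathcal S_j$,
$$|v|_\La+|P|_\La\lx a^{-1/4}\Omega_j(\La),\quad\|v\|_{H^2}\lx aN,\quad\|Q\|_{S(I_j)}\lx a,\quad\|Q\|_{S(J_k)}\lx a^5 .$$
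\end{proposition}

\begin{proof}
Each index of stage $i$ contributes a source of size $\lx a_i^5$ in $L^1_t\|\cdot\|_{(N_i)}$. There are $\lx a_i^{-4}$ such indices, and $\|v(0)\|_{(N_{j_0})}\lx a_{j_0}$. This gives the first two bounds.

For $t\le t_1$ the other two follow from \eqref{eucl} and \eqref{str2}. For $t\ge t_1$ we have the telescoping identity $v=\sum_k(1_{t\ge t_k}X_k+\tilde X_k)$, where
$$\tilde X_k(t)=-i\int_0^te^{i(t-t')\Delta_g}\NN(P_k)\,dt'-1_{t\ge t_k}e^{i(t-t_k)\Delta_g}\iota_kn(p_k).$$
Let $k\in\mathcal S_i$. By \eqref{str2}, $\|\tilde X_k\|_{S(J_k)}\lx a_i^5$. On $J_k$ the flow may be replaced by the Euclidean one, as in \eqref{eucl}. The part of the integral defining $n(p_k)$ over $|t|\ge N_i^{-3/2}$ is $O(N_i^{-c})$ in $\|\cdot\|_{(N_i)}$. So $\tilde X_k$ has $S$ norm $O(N_i^{-c})$ after $J_k$.

For $i\ge j/5$ we apply Proposition \ref{refocus}(a) to $X_k$. The errors, and the Euclidean waves outside their windows, add up to less than any power of $a$. Inside the window $J_k$ there remain $P_k$ and the Euclidean waves of $\rho_k$, $n(p_k)$ and $z_k$. The last three have $S$ norm $\lx a^5$.

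The terms with $i<j/5$ have total $H^2$ norm at most $N^{1/5+o(1)}$. Their $S(I_j)$ norm is therefore at most $N^{-1/20+o(1)}$. Summing over the windows of stage $j$ ends the proof.
\end{proof}

\subsection{Control of the error}
Define $r$ by $r(0)=0$ and
\begin{equation}\label{req}
(i\partial_t+\Delta_g)r=\NN(v+r)-\NN(P)-i\sum_k\delta_{t_k}\iota_k\tilde z_k .
\end{equation}
Here $r_k$ is the linear solution which agrees with $r$ at the left end of $J_k$, and $\tilde z_k,z_k'$ are the functions $z,z'$ which Proposition \ref{lin} associates with $r_k$. This definition is causal. The function $u=v+r$ solves the quintic NLS between the times $t_k$, and at $t_k$ it jumps by $\iota_k(z_k-\tilde z_k)$.

\begin{proposition}\label{err}
For every $\mathbf z$ the function $r$ exists on $[0,T)$. It satisfies $|r(t)|_\La\le\Omega_j(\La)$ on $I_j$, and $\tilde z_k\in\mathcal K_k$ for all $k$.
\end{proposition}

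\begin{proof}
We prove by induction that $|r|_\La\le c_j\Omega_j(\La)$ on $I_j$, where $c_j=\frac12+\sum_{j_0\le i\le j}a_i^{1/20}\le1$. Let $I$ be an initial segment of $I_j$. Let $\mathcal V(\La)$ be the integral over $I$ of the $|\cdot|_\La$ norm of the right-hand side of \eqref{req}. We make the bootstrap assumptions
\begin{equation}\label{boot}
\sup_I|r|_\La\le2\Omega_j(\La),\qquad\mathcal V(\La)\le a^{-1/20}\Omega_j(\La)\qquad\text{for all }\La .
\end{equation}
By \eqref{str} and \eqref{env2} they imply
\begin{equation}\label{rS}
\|r\|_{S(I)}+\sum_k\|r-r_k\|_{S(J_k\cap I)}\lx a^{1/5}.
\end{equation}

\emph{Perturbative terms.} We expand $\NN(P+Q+r)-\NN(P)$, ignoring conjugates. We estimate each monomial in $L^1(I;|\cdot|_\La)$ by \eqref{tame}, \eqref{rS} and Proposition \ref{app}.

Monomials with at least two factors $r$ contribute $\lx(a^{1/5}+a^{2/5-1/4})\Omega_j$. Those with at least two factors $Q$ contribute $\lx a^{3/4}\Omega_j$. Next,
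$$\|P^3Q\|_{L^1L^\infty}\lx a,\qquad\|P^3Q\|_{L^{4/3}L^2}\lx a^2N^{-1},\qquad\|P^3Q\|_{L^{4/3}H^2}\lx aN .$$
By interpolation, the $L^{4/3}_t$ norm of $|P^3Q|_\La$ is $\lx a^{4/3}\omega(\La/\uN)$. So $P^4Q$ and $P^3Qr$ contribute $\lx a^{1/12}\Omega_j$.

Only $\NN'(P)r$ remains. Replacing $r$ by $r_k$ on each $J_k$ costs
$$\lx a^4\mathcal V(\La)+a^4\omega(\La/\uN)\sum_k\|r-r_k\|_{S(J_k\cap I)}\lx a^2\Omega_j(\La).$$

\emph{The linear term.} By \eqref{env1}, Proposition \ref{lin} applies to $r_k$ with $A_k=Ca^{5/4}(\uN/\mu_k)^{1/3}$. In particular $\tilde z_k\in\mathcal K_k$. Together with the previous bounds, it also gives $\mathcal V(\La)\lx\Omega_j(\La)$. Since $\mu_k\ge\uN$ and $2/5>1/3$, the bound \eqref{phase} yields
\begin{equation}\label{schur}
\sum_{k\in\mathcal S_j}A_k\alpha_k^4\,\tilde\omega(\La/\mu_k)\le C_1a^{5/4}\omega(\La/\uN),
\end{equation}
where $C_1$ depends only on $C_0$.

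In Duhamel's formula, the forward radiation $\iota_k\tilde z_k$ is cancelled by the Dirac masses in \eqref{req}. For the backward radiation we use orthogonality. Consider the sum over one group,
$$Z=\sum_ke^{-it_k\Delta_g}\iota_k\overline{z_k'} .$$
For $l<k$ in the group we have $N^{-1}\le t_k-t_l\le\tau_k/3$. The scalar product of the corresponding terms has the same modulus as $\langle e^{i(t_k-t_l)\Delta_g}\iota_kz_k',\iota_lz_l'\rangle$. It is therefore negligible, by Proposition \ref{refocus}(b). Hence
$$\|Z\|_{L^2}\le C_\gamma K^{1/2}A_k\alpha_k^4\mu_k^{-1},\qquad\|Z\|_{H^2}\le C_\gamma KA_k\alpha_k^4\mu_k .$$
Since $|Z|_\La\le\min(\La\|Z\|_{L^2},\La^{-1/2}\|Z\|_{H^{3/2}})$, we get $|Z|_\La\le C_\gamma K^{7/8}A_k\alpha_k^4\tilde\omega(\La/\mu_k)$. An incomplete group at the end of $I$ contributes $\lx a^4\Omega_j$.

Collecting these bounds and using \eqref{schur}, we find on $I$
$$|r|_\La\le c_{j-1}\Omega_{j-1}(\La)+C_1\big(\gamma+C_\gamma K^{-1/8}\big)a^{5/4}\omega(\La/\uN)+a^{1/20}\Omega_j(\La).$$
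We choose $\gamma$, and then $K$, so that $C_1(\gamma+C_\gamma K^{-1/8})\le1/2$. The right-hand side is then at most $c_j\Omega_j(\La)$.

Both assumptions in \eqref{boot} have been improved. The suprema over $\La$ of $|r|_\La/\Omega_j$ and $\mathcal V/\Omega_j$ vary continuously in time, apart from jumps $\lx a^4$. By \eqref{rS} the solution continues. A continuity argument completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use all the sequences with $j_0\ge j_*$, as in Remark \ref{all}. The set of parameters $\mathbf z$ is compact and convex in a countable product of Fr\'echet spaces. By Proposition \ref{err}, the map $\mathbf z\mapsto(\tilde z_k)$ sends this set into itself. The map is continuous, because each $\tilde z_k$ is determined by smooth solutions on a compact subinterval of $[0,T)$, with finitely many jumps.

The Schauder--Tychonoff theorem gives a fixed point. Let $g$ be the corresponding metric. For each $j_0$ the function $u=v+r$ now has no jumps, so it is a smooth solution of the quintic NLS on $[0,T)$. Both $T$ and $\|u(0)\|_{H^1}\lx a_{j_0}$ tend to zero as $j_0\to\infty$.

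It remains to prove \eqref{rate}. Let $1<s<4/3$ and $t\in I_j$, so that $T-t=N^{-1+o(1)}$. Summing the envelopes over dyadic $\La$ gives
$$\|r(t)\|_{H^s}\lx a^{5/4}N^{s-1},\qquad\|v(t)\|_{H^s}\lx aN^{s-1}.$$
For $k\in\mathcal S_j$, the bound on $\|Q\|_{S(J_k)}$ provides a time $t'$ with $|t'-t_k|\le\mu_k^{-2}$ and $\|Q(t')\|_{L^\infty}\lx a^5N^{1/2}$. We pair $v(t')$ with $P_k(t')$, for which
$$a^2N^{-2}\lx\|P_k(t')\|_{L^2}^2,\qquad\|P_k(t')\|_{L^1}\lx aN^{-5/2},\qquad\|P_k(t')\|_{H^{-s}}\lx aN^{-1-s}.$$
This gives $aN^{s-1}\lx\|v(t')\|_{H^s}$. From one window to the next, $\|v\|_{H^s}$ changes by $\lx a^5N^{s-1}$. So the lower bound holds on all of $I_j$.

Therefore $\|u(t)\|_{H^s}=N^{s-1+o(1)}$ on $I_j$, which is \eqref{rate} with equality. For $s\ge4/3$, the inequality \eqref{rate} follows by interpolation with the bounded $H^1$ norm. In particular $T$ is the lifespan of $u$. \qed

\medskip
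We finally justify Remark \ref{rem:H1}. The $L^\infty$ norm is unbounded by the continuation criterion. The estimates above give $\int_{I_j}\|\NN(u)\|_{H^1}dt\lx a^{1/12}$, which is summable in $j$. Hence $u(t)$ converges in $H^1$ as $t\to T$.

\end{document}
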